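\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\title{Smooth Surfaces with No Local Isometric Immersion in $\R^3$
of Class $C^{1,\alpha}$, $\alpha>2/3$, or $W^{2,2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
\noindent\textbf{Abstract.} We construct a smooth Riemannian metric near the origin of the plane such that no neighborhood of the origin has an isometric immersion into $\R^3$ of class $C^{1,\alpha}$ with $\alpha>2/3$, or of class $W^{2,2}$. Thus the local existence theorem of Nash and Kuiper does not extend beyond the H\"older exponent $2/3$, and a smooth surface may fail to have any local realization of finite bending energy. The Gaussian curvature can vanish to any prescribed order $\ell\ge2$. We also prove a $W^{2,2}$ nonexistence theorem for the equation of prescribed Gaussian curvature, which disproves a conjecture of Khuri. The main tool is a multiplier which is coercive for a linearized equation of mixed type and annihilates the nonlinear part of the Monge-Amp\`ere operator.

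\medskip
\noindent\textit{Mathematics Subject Classification} (2020): 53A05, 53C42, 35M10, 35J96}

\section{Introduction}

Let $g$ be a smooth metric defined near the origin of $\R^2$, with Gaussian curvature $K$. Can some neighborhood of the origin be realized as a surface in $\R^3$, and how regular can that surface be? The question goes back to Schlaefli.

Classical theory gives a smooth realization if $g$ is analytic or $K(0)\ne0$. Lin \cite{Lin85,Lin86} obtained realizations of any finite differentiability when $K\ge0$ or $\nabla K(0)\neq0$, and Khuri \cite{Kh} did so when the Hessian of $K$ at the origin has a negative eigenvalue. Further cases are treated in \cite{HHL,HK}; see also the book \cite{HH}. With no hypothesis on $K$, there is always a $C^1$ realization by Nash and Kuiper \cite{Na,Ku}, and one of class $C^{1,\alpha}$ for each $\alpha<1/3$ by Cao, Hirsch and Inauen \cite{CHI}.

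In the other direction, Pogorelov \cite{Po} found a $C^{2,1}$ metric with no local $C^2$ realization. A preprint of Nadirashvili and Yuan \cite{NY02} states a smooth example with no $C^3$ realization, although their later paper \cite{NY08} lists the smooth problem as open. A recent preprint of OpenAI \cite{OA} constructs a smooth metric with no local $C^\infty$ realization.

These examples leave open whether every smooth surface has local realizations with bounded or square integrable principal curvatures, or at least of class $C^{1,\alpha}$ for all $\alpha<1$. Such realizations have more freedom than classical ones. Where $K<0$ they may have branch points, and they need not be limits of smooth realizations \cite{DKM}. We show that this freedom is not enough.

\begin{theorem}\label{t1}
Let $\ell\in\{2,3,\dots,\infty\}$. There is a smooth metric near the origin of $\R^2$, whose curvature vanishes at the origin to order exactly $\ell$, such that no neighborhood of the origin admits an isometric immersion into $\R^3$ of class $C^{1,\alpha}$ for any $\alpha>2/3$, or of class $W^{2,2}$.
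\end{theorem}

The companion problem asks for a graph with prescribed Gaussian curvature, that is, for a solution of
\begin{equation}\label{pgc}
u_{xx}u_{yy}-u_{xy}^2=K(x,y)\,(1+u_x^2+u_y^2)^2 .
\end{equation}

\begin{theorem}\label{t2}
Let $\ell\in\{2,3,\dots,\infty\}$. There is a smooth function $K$, vanishing at the origin to order exactly $\ell$, such that \eqref{pgc} has no Lipschitz solution of class $W^{2,2}$ in any neighborhood of the origin.
\end{theorem}

Theorem \ref{t1} follows from a perturbation result. Call $z_0$ a \emph{trough point} of a metric if near $z_0$ its curvature equals $d^2$, where $d$ is smooth, $d(z_0)=0$, $\nabla d(z_0)\ne0$, and the curve $\{d=0\}$ has nonzero geodesic curvature.

\begin{theorem}\label{t3}
Suppose that the origin is an accumulation point of trough points of a smooth metric $g_0$. Then there is a smooth function $\varphi$, vanishing to infinite order at the origin, such that $e^{2\varphi}g_0$ has no isometric immersion into $\R^3$ of class $C^{1,\alpha}$, $\alpha>2/3$, or $W^{2,2}$ in any neighborhood of the origin.
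\end{theorem}

\noindent\textbf{Remark.} 1) It was conjectured in \cite{Kh} that a class of equations containing \eqref{pgc} is locally solvable whenever $K$ vanishes to finite order. Theorem \ref{t2} disproves this. The case $\ell=2$ also shows that one positive eigenvalue of $\operatorname{Hess}K(0)$ does not suffice, contrary to a remark made there without proof. In fact, the only $2$-jets of $K$ not covered by the existence theorems above are, up to rotation, $cy^2$ with $c\ge0$, and each of these occurs among our examples.

2) By \cite{LP}, a prestrained elastic plate of thickness $h$ has least energy $O(h^2)$ per unit thickness exactly when its midplate metric has a $W^{2,2}$ isometric immersion. For our metrics this scaling fails on every disc about the origin.

3) The supremum of the exponents $\alpha$ for which all smooth surfaces have local $C^{1,\alpha}$ realizations in $\R^3$ therefore lies in $[1/3,2/3]$. We do not determine its value.

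\medskip
Each component of an isometric immersion solves the Darboux equation
\begin{equation}\label{darboux}
\det(u_{ij}-\Gamma_{ij}^ku_k)=K\det g\,(1-|\nabla u|_g^2).
\end{equation}
We arrange that $K\approx x^2+y^2-r^2$ near some point. Linearizing at a function close to $x^2/2$ gives the model operator $\mathcal Lw=w_{yy}+((x^2+y^2-r^2)w_x)_x$. Put $Mw=8xw_x+yw_y-3w$. For compactly supported $w$,
\begin{equation}\label{model}
\int \mathcal Lw\,Mw=\frac12\int 13w_y^2+(15x^2+y^2+r^2)w_x^2,
\qquad \int (w_{xx}w_{yy}-w_{xy}^2)\,Mw=0 .
\end{equation}
The first identity gives an energy estimate. The second shows that it holds for the nonlinear equation, with no control of the second derivatives of $w$. If we now add a small bump to the curvature at the origin, the estimate allows too little energy for the wave which the bump must send along the characteristics.

The use of a negatively curved region inside a positively curved one, with a concentrated perturbation of the metric, is shared with \cite{OA}, where the argument works with height functions bounded in $C^8$. Nonsolvability by testing appears earlier in \cite{Kh2}. Multipliers for equations of mixed type are due to Friedrichs and Morawetz, and are the basis of \cite{Kh}. We also use the commutator estimate of \cite{CET,CDS}, iteration by compactness as in \cite{Ca}, and the link between degenerate Monge-Amp\`ere equations and the Grushin operator from \cite{Gu,DS}.

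Section 2 treats weak solutions. In Section 3 we approximate them by polynomials at all small scales. Section 4 proves the estimate modeled on \eqref{model} and derives the obstruction. In Section 5 we show that a convex surface near a trough point always has a point at which the obstruction applies. The examples are assembled in Section 6.

\section{Weak Solutions}

We write $z=(x,y)$, $D$ for coordinate derivatives, $\dv$ for the Euclidean divergence, and $B_s=\{|z|<s\}$. Symmetric matrices are identified with bilinear forms. Let $\Gamma$ be the Christoffel symbols of a smooth metric $g$, let $\mu$ be a positive constant multiple of $\sqrt{\det g}$, and let $\nabla^2u=(u_{ij}-\Gamma^k_{ij}u_k)$. We study operators
\begin{equation}
\Phi(u)=\det\nabla^2u-k(z)f(z,Du)
\end{equation}
with smooth $k$ and $f$. The \emph{Darboux operator} of $g$ is the one given by \eqref{darboux}.

Put $A_v=\cof\nabla^2v$ and $R=\cof\operatorname{Ric}$. The Ricci identity $\dv_g((\Delta v)g-\nabla^2v)=-\operatorname{Ric}(\nabla v)$ reads in coordinates
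\begin{equation}\label{ricci}
\mu^{-1}A_v:\nabla^2w=\dv(\mu^{-1}A_vDw)+\mu^{-1}R(Dv,Dw).
\end{equation}
So the divergence in \eqref{ricci} is symmetric in $v$ and $w$. It follows that
\[
T(v_1,v_2,v_3)=\int\mu^{-1}A_{v_1}(Dv_2,Dv_3)
\]
is symmetric in all three arguments, provided one of them has compact support. For smooth $P$ and $w$, \eqref{ricci} also gives
\begin{equation}\label{diff}
\mu^{-1}\big(\Phi(P+w)-\Phi(P)\big)=\dv(aDw)+\tfrac12\dv(\mu^{-1}A_wDw)+b\cdot Dw+G(z,Dw),
\end{equation}
where $a=\mu^{-1}A_P$, $b=\mu^{-1}(R\,DP-kf_p(z,DP))$, and $|G|\le C(|R|+|k|)|Dw|^2$ for bounded $Dw$. By the symmetry of $T$,
\begin{equation}\label{weak}
\int\psi\dv(\mu^{-1}A_wDw)=-\int\mu^{-1}A_\psi(Dw,Dw),\qquad \psi\in C_c^\infty .
\end{equation}
These formulas define $\Phi(u)$ as a distribution for every Lipschitz $u$, continuously with respect to bounded a.e.\ convergence of $Du$. By a \emph{solution} of $\Phi$ we mean a Lipschitz function with $\Phi(u)=0$ such that, locally,
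\begin{equation}\label{besov}
\|Du(\cdot+h)-Du\|_{L^3}=o(|h|^{2/3})\quad\text{as }h\to0 .
\end{equation}
It is \emph{convex} on an open set if $\nabla^2u\ge0$ there in the sense of distributions. Condition \eqref{besov} holds in $C^{1,\alpha}$ for $\alpha>2/3$. It holds in $W^{2,2}$ by the inequality $\|v\|_{L^3}^3\le C\|v\|_{L^2}^2\|v\|_{W^{1,2}}$. We denote mollification at scale $s$ by a superscript $s$.

\begin{lemma}\label{moll}
Let $u$ be a solution, and let the vector field $Z$ and the functions $c,c'$ be smooth with compact support. Then $\int\mu^{-1}\Phi(u^s)(Z\cdot Du^s+cu^s+c')\to0$ as $s\to0$.
\end{lemma}

\begin{proof}
We have $\det D^2u=(u_xu_y)_{xy}-\frac12(u_x^2)_{yy}-\frac12(u_y^2)_{xx}$ and $2u_ku_{ij}=(u_ku_i)_j+(u_ku_j)_i-(u_iu_j)_k$. Hence $\Phi(u^s)=\Phi(u^s)-\Phi(u)^s$ is a sum of derivatives of order at most one of terms
\[
D\big(Du^s\otimes Du^s-(Du\otimes Du)^s\big)\qquad\text{and}\qquad F(\cdot,Du^s)-F(\cdot,Du)^s,
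\]
with $F$ smooth. Let $\omega=o(s^{2/3})$ be the supremum of the left side of \eqref{besov} over $|h|\le s$. In $L^{3/2}$ the first term is $O(\omega^2/s)$, by the commutator estimate of \cite{CET}, and the second is $O(\omega+s)$. Both are $o(s^{1/3})$, while the test function is $O(s^{-1/3})$ in $W^{1,3}$.
\end{proof}

\begin{lemma}\label{height}
Let $X$ be an isometric immersion of a smooth metric $g$, of class $C^{1,\alpha}$ with $2/3<\alpha<1$ or of class $W^{2,2}$. For each unit vector $\mathbf e$, the function $u=X\cdot\mathbf e$ is a solution of the Darboux operator of $g$.
\end{lemma}

\begin{proof}
Let $\nu$ be the unit normal. In the $W^{2,2}$ case $X_{ij}=\Gamma_{ij}^kX_k+\II_{ij}\nu$ a.e. The identity
$X_{xx}\cdot X_{yy}-|X_{xy}|^2=(g_{12})_{xy}-\frac12(g_{11})_{yy}-\frac12(g_{22})_{xx}$
holds by approximation, and gives $\det\II=K\det g$. Since $\nabla^2u=(\nu\cdot\mathbf e)\II$ and $(\nu\cdot\mathbf e)^2=1-|\nabla u|_g^2$, we obtain \eqref{darboux}.

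In the H\"older case $u^s$ solves \eqref{darboux} for the metric $\tilde g$ induced by $X^s$, and $\tilde g-g=O(s^{2\alpha-1})$ in $C^1$ by \cite[\S1.2]{CDS}. As $D^2u^s=O(s^{\alpha-1})$, replacing $\tilde\Gamma$ by $\Gamma$ changes the left side of \eqref{darboux} by $O(s^{3\alpha-2})$. On the right, $\tilde K\det\tilde g-K\det g$ has the form $\dv O(s^{2\alpha-1})+O(s^{2\alpha-1})$, and it multiplies a bounded function whose gradient is $O(s^{\alpha-1})$. This product tends to zero in distributions.
\end{proof}

We use the following known result. The H\"older case, due to Borisov, is in \cite[\S1.2]{CDS}, combined with the regularity theory of convex surfaces quoted there. The Sobolev case is \cite[Theorem 2.1]{HV}.

\begin{theorem}\label{pos}
An isometric immersion into $\R^3$ of a smooth surface with $K>0$ is smooth if it is of class $C^{1,\alpha}$, $\alpha>2/3$, or of class $W^{2,2}$.
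\end{theorem}

Fix a disc $B$, an exponent $\alpha\in(2/3,1)$ and a number $H$. Let $\X(g)$ be the set of isometric immersions $X$ of $(B,g)$ with
\[
[DX]_{C^\alpha(B)}\le H\qquad\text{or}\qquad\|D^2X\|_{L^2(B)}\le H .
\]
If $g_n\to g$ uniformly and $X_n\in\X(g_n)$, then after translations a subsequence converges uniformly and in $W^{1,2}$ to an element of $\X(g)$.

\begin{lemma}\label{osc}
Let $g$ range over smooth metrics which are uniformly positive and bounded in $C^2(B)$, and let $X\in\X(g)$.

$i)$ If $K>0$ on an annulus $\{s_1<|z-z_0|<s_2\}\subset B$, then the oscillation of $\nu$ on $\{s_1/\theta<|z-z_0|<\theta s_2\}$ tends to zero with $\theta$, uniformly in all the data.

$ii)$ If $K\ge0$ has finitely many zeros, then $DX$ has a uniform modulus of continuity on each compact subset of $B$. For one choice of $\nu$ we have $\II>0$ off the zeros, and $X\cdot\mathbf e$ is convex where $\nu\cdot\mathbf e>0$.
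\end{lemma}

\begin{proof}
The continuity statements need proof only in the Sobolev case. Let $\Omega$ be a domain bounded by finitely many circles, with $K>0$ on $\overline\Omega$. Suppose that $\int_\Omega K\,dA$ and the total length $\epsilon$ of $\nu(\partial\Omega)$ are small. Cover $\nu(\partial\Omega)$ by disjoint closed caps with radii summing to at most $\epsilon$. Since $\nu$ is an open map, the complement of the caps is either contained in $\nu(\Omega)$ or disjoint from it. The first case is excluded by area, so the oscillation of $\nu$ on $\Omega$ is at most $2\epsilon$.

By the bound on $\int|D\nu|^2$, any range of radii $(s,s/\sqrt\theta)$ contains a circle whose image has length $O(|\log\theta|^{-1/2})$. This proves $(i)$. For $(ii)$, take such a circle and delete from its interior arbitrarily small discs about the zeros, whose boundaries have arbitrarily short images. This gives a uniform modulus of continuity for $\nu$.

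The form $\II$ is definite on the connected set $\{K>0\}$, and we choose $\nu$ to make it positive. Along a short geodesic avoiding the zeros, the unit tangent $\mathbf t$ of the image satisfies $\mathbf t'=\II(\mathbf t,\mathbf t)\nu$. Taking the scalar product with one value of $\nu$ bounds $\int\II(\mathbf t,\mathbf t)$ by a multiple of the oscillation of $\nu$. So $\mathbf t$ and $\nu\times\mathbf t$, which are the images of a parallel frame, have small oscillation. This gives the modulus for $DX$. Finally, isolated points are removable for the inequality $\nabla^2u\ge0$ when $Du$ is bounded.
\end{proof}

\section{Approximation by Polynomials}

Here we show that closeness of a solution to a polynomial passes from one scale to the next. Fix an integer $j\ge6$, and set
\[
N=80j+\tfrac12,\qquad m=2N .
\]
We consider a family of operators on a fixed disc about the origin, each labeled with a number $r\in[0,1]$. Put $\rho=|z|+r$, and let $O_p$ denote a function whose derivatives of each order $q\le p$ are bounded near the origin by $C\rho^{p-q}$. We assume, uniformly in the family, that $\Gamma,k,f$ are bounded in $C^\infty$ on compact sets and that
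\begin{equation}\label{hyp}
\Gamma(0)=0,\qquad \mu(0)=1,\qquad \Gamma=O_3,\qquad k=O_2 .
\end{equation}
Then $\mu=1+O_4$ and $R=O_2$.

A \emph{jet} for $\Phi$ is a polynomial $P$ of degree at most $m$ with $P_{xx}(0)>0$ and $\Phi(P)=O(|z|^{m-1})$. The equation can be solved for $P_{yy}$. Hence a jet is determined by its Cauchy data $P(x,0)$, $P_y(x,0)$, which are otherwise arbitrary, and it depends smoothly on these data and on the Taylor coefficients of $\Phi$.

The \emph{adapted coordinates} of $P$ are obtained by the shear $x\mapsto x+\text{const}\cdot y$ which makes $P_{xy}(0)=0$. We say that $P$ is \emph{$\Lambda$-bounded} if its coefficients are at most $\Lambda$ in absolute value, and if $P_{xx}(0)$, $f(0,DP(0))$ and $k_{yy}(0)$ are at least $1/\Lambda$ in adapted coordinates. From now on we use adapted coordinates, and constants may depend on $j$, $\Lambda$ and the family. Define
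\[
Q_t=\{|x|<t^2,\ |y|<t\},\qquad \|w\|_t^2=\frac1{|Q_t|}\int_{Q_t}w^2 .
\]
In $\|u-P\|_t$ the box is always the one adapted to $P$.

For a $\Lambda$-bounded jet, the coefficients of \eqref{diff} satisfy
\begin{equation}\label{coef}
a^{22}=a_0+O_1,\qquad a^{12}=a_0\kappa x+O_2,\qquad a^{11}=O_2,\qquad b=O_2,
\end{equation}
with $a_0=P_{xx}(0)$ and $\kappa$ bounded. Indeed $a^{12}=O_1$ and
\begin{equation}\label{deta}
\det a=\mu^{-2}\big(kf(z,DP)+\Phi(P)\big)=O_2,
\end{equation}
so $a^{11}=O_2$. This gives $P_{xyy}(0)=O(r)$, and then the formula for $a^{12}$. Set
\[
E(w)=(a^{22}w_y+a^{12}w_x)^2+k_+w_x^2 .
\]
For $\Omega\subset Q_1$, let $\Omega_t$ be its image under $(\xi,\eta)\mapsto(t^2\xi,t\eta)$. We always write
\[
w=u-P,\qquad W(\xi,\eta)=t^{-N}w(t^2\xi,t\eta),\qquad \varepsilon=t^{N-4}.
\]

\begin{lemma}\label{cacc}
Let $\Omega'\Subset\Omega\subset Q_1$ be open, let $t$ be small and $r\le t$, and let $P$ be a $\Lambda$-bounded jet. Suppose that $|Du|\le\Lambda$ and $\|w\|_t\le t^N$, and that on $\Omega_t$ we have $k\ge0$ and $u$ is a convex solution. Then
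\[
\sup_{\Omega'_t}\,(|w|+|Dw|)\le C\varepsilon^{1/3},\qquad
\int_{\Omega'}\varepsilon^2|DW|^4\le C,\qquad
\int_{\Omega'_t}E(w)\le Ct^{2N+1}.
\]
\end{lemma}

\begin{proof}
Let $V=\varepsilon W$. By convexity, $D^2w\ge-\nabla^2P+\Gamma^kw_k$, so \eqref{hyp} and \eqref{coef} give $D^2V\ge-C$ on $\Omega$. The interior estimate for convex functions yields, for a.e.\ $q\in\Omega'$ and all $s$ below a fixed $s_0$,
\[
|V(q)|+s|DV(q)|\le C\Big(s^2+s^{-2}\int_{B_s(q)}|V|\Big).
\]
Since $\|V\|_{L^2(Q_1)}\le2\varepsilon$, the choice $s=\varepsilon^{1/3}$ proves the first bound. Let $V^*$ be the maximal function of $V1_{Q_1}$. The choice $s=\min(s_0,\sqrt{V^*(q)})$, together with the first bound, gives $|DV|^2\le CV^*$. The second bound now follows from the maximal theorem.

For the third, take a cutoff $\zeta\ge0$ supported in $\Omega_t$, equal to one on $\Omega'_t$, and fixed in the variables $(\xi,\eta)$. Multiply \eqref{diff} by $\zeta w$. Use $T(w,\zeta,w^2)=T(\zeta,w,w^2)$ and
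$a+\frac12\mu^{-1}A_w=\frac12(a+\mu^{-1}A_u)\ge\frac12a$ to obtain
\[
\int\zeta\,a(Dw,Dw)\le\int w^2\dv(aD\zeta-\zeta b)-\mu^{-1}wA_\zeta(Dw,Dw)+2\zeta w\big(G+\mu^{-1}\Phi(P)\big).
\]
To justify this, do the computation for $u^s$, which satisfies $\nabla^2u^s\ge-Cs$, and apply Lemma \ref{moll}.

By \eqref{deta}, $a(Dw,Dw)\ge cE(w)-Ct^{m-1}$ on $\Omega_t$. By \eqref{coef}, the first term on the right is at most $Ct^{-2}\int w^2\le Ct^{2N+1}$. We have $|A_\zeta(Dw,Dw)|+|G|\le Ct^2|DV|^2$, so these terms contribute at most
\[
Ct^{2N+1}\int_{\operatorname{supp}\zeta}|W|\,\varepsilon|DW|^2\,d\xi\,d\eta\le Ct^{2N+1},
\]
by the second bound on a set slightly larger than $\Omega'$. The remaining errors are $O(t^{m+2})$.
\end{proof}

\begin{lemma}\label{step}
Given $\Lambda$ and $C_*$, there are $\lambda\in(0,\frac14)$, $C_1$ and $t_0>0$ with the following property. Let $t\le t_0$, $r\le t^4$, and let $P$ be a $\Lambda$-bounded jet. Suppose that $|Du|\le\Lambda$ on $Q_t$, that on $Q_t\setminus\overline{B}_{t^3}$ we have $k\ge0$ and $u$ is a convex solution, and that
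\[
\|u-P\|_t\le t^N,\qquad\int_{Q_{t/2}}E(u-P)\le C_*t^{2N+1}.
\]
Then there is a jet $P'$, with coefficients within $C_1t^{1/2}$ of those of $P$, such that $\|u-P'\|_{\lambda t}\le\frac12(\lambda t)^N$.
\end{lemma}

\begin{proof}
It suffices to take any sequence of data with $t\to0$ and prove the conclusion along a subsequence, with $\lambda$ and $C_1$ independent of the sequence. In the variables $(\xi,\eta)$, the right side of \eqref{diff} divided by $t^{N-2}$ is a nonlinear operator $\Psi_t(W)$. Its principal linear coefficients are $t^{-2}a^{11}$, $t^{-1}a^{12}$ and $a^{22}$. By \eqref{coef} and \eqref{deta}, along a subsequence $\Psi_t$ converges to
\[
\Psi_0(W)=a_0W_{\eta\eta}+a_1\eta^2W_{\xi\xi},
\]
smoothly as a function of $(\xi,\eta,DW,D^2W)$. Here $a_0,a_1$ lie in a fixed compact subset of $(0,\infty)$. Also $t^{-2}k$ converges to a positive multiple of $\eta^2$.

The energy hypothesis bounds $W$ in $W^{1,2}(Q_{1/2}\cap\{|\eta|>s\})$ for each $s>0$, once $t$ is small. It also bounds in $L^2(Q_{1/2})$ the derivative of $W$ along a vector field which converges smoothly to $a_0\partial_\eta$. Integrating along that field gives $\int_{Q_{1/3}\cap\{|\eta|<s\}}W^2\le Cs$. So a subsequence converges in $L^2(Q_{1/3})$ to a function $W_0$, of norm at most $2$, with $\partial_\eta W_0$ and $\eta\partial_\xi W_0$ in $L^2$.

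On compact subsets of $Q_{1/3}\setminus\{0\}$, the function $\varepsilon|DW|^2$ is bounded in $L^2$ by Lemma \ref{cacc}. It tends to zero in $L^1$ away from $\eta=0$, and therefore in $L^1$ on these compact sets. By \eqref{weak} it dominates the nonlinear terms in the weak equation. Since $t^{2-N}\Phi(P)\to0$, we obtain $\Psi_0(W_0)=0$ away from the origin. The origin is removable, because a cutoff adapted to $Q_s$ has $\int\zeta_\eta^2+\eta^2\zeta_\xi^2=O(s)$.

By H\"ormander's theorem \cite{Ho}, $W_0$ is smooth, with uniform interior estimates. Give $\xi$ weight two and $\eta$ weight one, and let $W_1$ be the part of the Taylor series of $W_0$ of weight at most $N-\frac12$. As $\Psi_0$ is homogeneous, $\Psi_0(W_1)=0$. For a suitable fixed $\lambda$,
\[
|W_0-W_1|\le C\lambda^{N+1/2}\le\tfrac14\lambda^N\quad\text{on }Q_\lambda .
\]
Let $P'$ be the jet with the Cauchy data of $P+t^NW_1(x/t^2,y/t)$. These differ from the data of $P$ by $O(t^{1/2})$, which determines $C_1$.

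The polynomial $W'=t^{-N}(P'-P)(t^2\xi,t\eta)$ has the Cauchy data of $W_1$, and $\Psi_t(W')=O(|(\xi,\eta)|^{m-1})$. Solving recursively for its coefficients shows that $W'\to W_1$. In particular $P'_{xy}(0)=O(t^{N-3})$, so the rescaled box of $P'$ at scale $\lambda t$ converges to $Q_\lambda$. Hence $\limsup t^{-N}\|u-P'\|_{\lambda t}\le\frac14\lambda^N$.
\end{proof}

We call $u$ \emph{regular} for $\Phi$ if there are $\Lambda$, numbers $t_i\to0$ and $\Lambda$-bounded jets $P_i$ with $\|u-P_i\|_{t_i}\le\frac12t_i^N$.

\begin{proposition}\label{reg}
Let $\Phi_n$ satisfy \eqref{hyp} with $r=0$ and $k_n\ge0$. Suppose that $\Gamma_n\to0$, $k_n\to cy^2$ and $f_n\to c'$ smoothly, with constants $c,c'>0$. Let $u_n$ be uniformly Lipschitz convex solutions, converging uniformly near the origin to a smooth function $U$ with $\det D^2U=cc'y^2$ and $U_{xx}(0)>0$. Then $u_n$ is regular for $\Phi_n$ when $n$ is large.
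\end{proposition}

\begin{proof}
Let $P_\infty$ be the Taylor polynomial of $U$ of degree $m$. Choose $\Lambda$ so that it bounds the gradients of the $u_n$, and so that for large $n$ all jets in a fixed neighborhood of $P_\infty$ are $\Lambda$-bounded. Take $C_*$ from Lemma \ref{cacc} with $\Omega=Q_1$, $\Omega'=Q_{1/2}$. Fix $t\le t_0$ so small that $\|U-P_\infty\|_t\le\frac12t^N$ and that a total change of $C_1\sum_{i\ge0}(\lambda^it)^{1/2}$ stays well inside this neighborhood. For large $n$, the jet $P$ for $\Phi_n$ with the Cauchy data of $P_\infty$ satisfies $\|u_n-P\|_t\le t^N$. Lemmas \ref{cacc} and \ref{step} now apply inductively at all the scales $\lambda^it$.
\end{proof}

\section{The Basic Estimate and the Obstruction}

We now prove that a regular solution cannot survive a certain perturbation of the equation. Let $\Phi_0$ satisfy \eqref{hyp} with $r=0$, and assume that $D^2k_0(0)$ is positive definite. For small $r>0$ put $\delta=r^{20}$. We perturb in two stages.

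\begin{itemize}
\item[(A)] The coefficients of $\Phi'_r$ differ from those of $\Phi_0$ by $O(r^2)$ in $C^\infty$ on compact sets. Moreover $\Gamma'_r(0)=0$, $\mu'_r(0)=1$ and $k'_r(0)=-c_0r^2$, with $c_0>0$ fixed.
\item[(B)] The coefficients of $\Phi_r$ agree with those of $\Phi'_r$ off the support of $\chi(z/\delta)$, where $\chi\in C_c^\infty(\R^2\setminus\{0\})$ is fixed, nonnegative and not zero. We have $k_r=k'_r-\mathcal D(\delta^j\chi(z/\delta))$ for a fixed smooth elliptic operator $\mathcal D$ of second order. The changes in $\Gamma,\mu,f$ have derivatives of order $q\ge0$ bounded by $C_q\delta^{j-1-q}$ on compact sets.
\end{itemize}

The operators $\Phi'_r$ form a family as in Section 3, with $k'_r\ge c\rho^2$ for $|z|\ge Cr$. Since $j\ge6$, all the changes in (B) are $O_3$, so \eqref{hyp} and \eqref{coef} hold for $\Phi_r$ too. The two operators have the same jets. For a $\Lambda$-bounded jet,
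\begin{equation}\label{kick}
\Phi_r(P)=O(|z|^{m-1})+\omega,\qquad
\omega=\delta^{j-2}\big[f(0,DP(0))\,(\mathcal D_0\chi)(z/\delta)+O(\delta)\big],
\end{equation}
where $\omega$ is supported in $B_{C\delta}$ and $\mathcal D_0$ is the principal part of $\mathcal D$ at the origin. Set
\[
e(w)=w_y^2+\rho^2w_x^2,\qquad \tau=\delta^{j-1/8}/r .
\]

\begin{lemma}[Basic Estimate]\label{basic}
Let $t$ be small, $r\le t^4$, and let $P$ be a $\Lambda$-bounded jet. Let $u$ be a solution of $\Phi_r$ on $Q_t$, convex on $Q_t\setminus\overline B_{t^3}$, with $|Du|\le\Lambda$ and $\|w\|_t\le t^N$. Then
\[
\int_{Q_{t/2}}e(w)\le C(t^{2N+1}+\tau^2).
\]
\end{lemma}

\begin{proof}
All coefficients in this proof are those of $\Phi_r$.

\emph{Step 1: the identity.} For a compactly supported vector field $Z$ put
\[
c=-\tfrac13\mu^{-1}\dv(\mu Z),\qquad Mw=Z\cdot Dw+cw .
\]
Suppose first that $w$ is smooth. The integral of $\mu^{-1}A_w(Dw,Dw)$, over a fixed domain containing the support of $Z$, is unchanged if $w$, $\Gamma$ and the density $\mu$ are all pulled back by the flow of $Z$. Differentiating along the flow gives
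\[
3T(w,w,Z\cdot Dw)=\int\mu^{-1}\big[-3cA_w+\cof(S^kw_k)\big](Dw,Dw),
\]
where $S$ is the Lie derivative of the connection,
\[
S^k_{ij}=\partial_i\partial_jZ^k+Z^l\partial_l\Gamma^k_{ij}+\Gamma^k_{lj}\partial_iZ^l+\Gamma^k_{il}\partial_jZ^l-\Gamma^l_{ij}\partial_lZ^k .
\]
Since $T(w,w^2,c)=T(c,w,w^2)$, we also have
$T(w,w,cw)=\int\mu^{-1}[cA_w+wA_c](Dw,Dw)$.
The terms containing $A_w$ cancel in $T(w,w,Mw)$. Multiplying \eqref{diff} by $Mw$ and integrating by parts therefore leaves no second derivatives of $w$ on the right. Apply this to $u^s-P$ and use Lemma \ref{moll}. For our solution we obtain
\begin{equation}\label{ident}
-\int\mu^{-1}\Phi_r(P)Mw=\int I(Dw,Dw)+\tfrac12w^2\dv(aDc)+(b\cdot Dw+G)Mw-J,
\end{equation}
where, for a constant covector $p$,
\begin{align*}
I(p,p)&=\tfrac12(Z\cdot Da)(p,p)+(\tfrac12\dv Z-c)\,a(p,p)-a\big(p,D(Z\cdot p)\big),\\
J&=\tfrac12\mu^{-1}\big[\tfrac13\cof(S^kw_k)+wA_c\big](Dw,Dw).
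\end{align*}

\emph{Step 2: the vector field.} In this step only, add a bounded multiple of $x$ to $y$ so that $D^2k_0(0)$ is diagonal. This preserves \eqref{coef} and changes $e(w)$ by bounded factors. By \eqref{deta} and (A),
\[
a^{11}=a_0\kappa^2x^2+\beta_1x^2+\beta_2y^2-\beta_3r^2+O_3,
\]
with $C^{-1}\le\beta_i\le C$. Define
\[
Z_0=(8x+\kappa xy)\,\partial_x+(y+\kappa y^2)\,\partial_y,
\]
and let $I_0,J_0$ be the expressions above for $Z=Z_0$. For this field $\frac12\dv Z-c=\frac{15}2+O(\rho)$, and direct substitution gives
\begin{align*}
I_0^{22}&=(\tfrac{15}2-1)a_0+O(\rho),\\
I_0^{12}&=(4+\tfrac{15}2-5)a_0\kappa x+O(\rho^2),\\
I_0^{11}&=(8+\tfrac{15}2-9)a_0\kappa^2x^2+\tfrac12(15\beta_1x^2+\beta_2y^2+\beta_3r^2)+O(\rho^3).
\end{align*}
Consequently, for small $\rho$,
\begin{equation}\label{coerc}
\begin{split}
I_0(Dw,Dw)&=\tfrac{13}2a_0(w_y+\kappa xw_x)^2+\tfrac12(15\beta_1x^2+\beta_2y^2+\beta_3r^2)w_x^2+O(\rho)e(w)\\
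&\ge C^{-1}e(w).
\end{split}
\end{equation}

Next, $(D^2Z_0^k)w_k=\kappa(Dw\otimes Dy+Dy\otimes Dw)$. The cofactor matrix of this vanishes on $(Dw,Dw)$, since $\cof(F)(p,p)=F(p^\perp,p^\perp)$. The remaining part of $S$ is $O(\rho^3)$. Also $c=-3-\kappa y+O_4$, so $A_c=O(\rho^2)$. As $Dw$ is bounded,
\begin{equation}\label{cubic}
|J_0|\le C(\rho^3|Dw|^3+\rho^2|w||Dw|^2)\le Ct\,(e(w)+w^2)\quad\text{on }Q_t .
\end{equation}

\emph{Step 3: the cutoff.} Return to adapted coordinates, in which $|Z_0^1|\le C|x|$ and $|Z_0^2|\le C\rho$. Take $Z=\zeta Z_0$, where $\zeta=\zeta_0(x/t^2)\zeta_0(y/t)$ and $\zeta_0\in C_c^\infty(-1,1)$ is nonnegative and equals one on $[-\frac12,\frac12]$. Let $\Sigma=\operatorname{supp}\zeta\setminus Q_{t/2}$. On $\Sigma$ we have $\rho\ge t^2/C$ and $e(w)\le CE(w)$. Lemma \ref{cacc} with $\Omega=Q_1\setminus\overline Q_{1/4}$ gives
\begin{equation}\label{ann}
\int_\Sigma e(w)\le Ct^{2N+1},\qquad \sup_\Sigma\,(|w|+|Dw|)\le C\varepsilon^{1/3}.
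\end{equation}
We have
\[
I(Dw,Dw)=\zeta I_0(Dw,Dw)+\tfrac56(Z_0\cdot D\zeta)\,a(Dw,Dw)-a(D\zeta,Dw)\,Z_0\cdot Dw .
\]
Here $|Z_0\cdot D\zeta|\le C$. Since $\zeta_y$ is supported in $|y|\ge t/2$, \eqref{coef} gives $|a(D\zeta,Dw)|\le C\rho t^{-2}e(w)^{1/2}$. Moreover
\[
\rho t^{-2}|Z_0\cdot Dw|\le C\rho t^{-2}(t^2|w_x|+\rho|w_y|)\le Ce(w)^{1/2}.
\]
Thus $I(Dw,Dw)\ge-Ce(w)$ on $\Sigma$. There we also have $|S|+|A_c|\le Ct^{-4}$ and $|Dw|^2\le Ct^{-4}e(w)$, so $|J|\le Ct^{-8}\varepsilon^{1/3}e(w)\le Ce(w)$.

On all of $Q_t$, the function $c$ is bounded in $C^2$ in the variables $(\xi,\eta)$, so $|\dv(aDc)|\le Ct^{-2}$. Furthermore $|(b\cdot Dw+G)Mw|\le C\rho^2|Dw|(t|Dw|+|w|)\le Ct(e(w)+w^2)$. Inserting these bounds, \eqref{kick} and \eqref{coerc}--\eqref{ann} into \eqref{ident}, we find for small $t$
\[
\int_{Q_{t/2}}e(w)\le Ct^{2N+1}+C\int|\omega||Mw| .
\]

\emph{Step 4: the source.} On the support of $\omega$ we have $|Mw|\le C(\delta|Dw|+|w|)$, because $Z(0)=0$. By H\"older's inequality and the Sobolev inequality on $B_r$,
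\begin{align*}
\int|\omega||Mw|&\le C\delta^{j}\|Dw\|_{L^2(B_r)}+C\delta^{j-1/8}\|w\|_{L^{16}(B_r)}\\
&\le C\tau\big(r\|Dw\|_{L^2(B_r)}+\|w\|_{L^2(B_r)}\big).
\end{align*}
Since $r^2|Dw|^2\le Ce(w)$ and $B_r\subset Q_{t/2}$, Cauchy's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{obst}
Let $u_0$ be regular for $\Phi_0$, and let $s_0>0$. There is no sequence $r\to0$ for which $\Phi_r$ has uniformly Lipschitz solutions $u_r$ on $B_{s_0}$, convex on $B_{s_0}\setminus\overline B_{r^{3/4}}$, that converge uniformly to $u_0$.
\end{proposition}

\begin{proof}
Suppose there is. Take $\Lambda$, $t_i$, $P_i$ from the definition of regularity, with $\Lambda$ also bounding the gradients of the $u_r$. We use Lemmas \ref{step} and \ref{basic} with $2\Lambda$. Fix $t_i$ so small that they apply, and that the total change of the jets in the iteration keeps them $2\Lambda$-bounded. For small $r$, the jet $P$ for $\Phi'_r$ with the Cauchy data of $P_i$ satisfies $\|u_r-P\|_{t_i}\le t_i^N$, and $\tau^2\le t_i^{2N+1}$.

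Whenever $\tau^2\le t^{2N+1}$ we have $t^{80j+1}\ge\tau\ge r^{20j}$, so $r\le t^4$. Since $E\le Ce$, Lemma \ref{basic} then supplies the energy hypothesis of Lemma \ref{step}. That lemma applies to $\Phi'_r$, which agrees with $\Phi_r$ outside $B_{t^3}$. We may therefore pass from $t$ to $\lambda t$ until we reach the last scale with $\tau^2\le t^{2N+1}$. At this scale $t^{2N+1}\le C\tau^2$, and Lemma \ref{basic} gives, for the current jet $P$ and $w=u_r-P$,
\begin{equation}\label{small}
\|Dw\|_{L^2(B_r)}\le C\tau/r=C\delta^{j-1/8}r^{-2}.
\end{equation}

We now test the equation along a characteristic. By \eqref{deta} and (A), $a(0)=a_0\operatorname{diag}(-\sigma^2,1)$ with $0<\sigma\le Cr$. Let
\[
\psi=\psi_1\Big(\frac{x-\sigma y}{\delta}\Big)\,\psi_2\Big(\frac y{\sqrt\delta}\Big),
\]
where $\psi_1,\psi_2\in C_c^\infty(\R)$ are fixed, $\psi_2=1$ near zero, and $\psi_1(s)=s^2$ on a large interval. The support of $\psi$ has area $O(\delta^{3/2})$ and lies in $B_{C\sqrt\delta}\subset B_r$. By \eqref{diff} and \eqref{weak},
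\begin{equation}\label{test}
\int\mu^{-1}\Phi_r(P)\psi=\int a(Dw,D\psi)+\tfrac12\mu^{-1}A_\psi(Dw,Dw)-(b\cdot Dw+G)\psi .
\end{equation}
We have $\int(x-\sigma y)^2\mathcal D_0\chi=\mathcal D_0\big((x-\sigma y)^2\big)\int\chi$, which is bounded away from zero by ellipticity. So by \eqref{kick} the left side of \eqref{test} is at least $\delta^j/C$ in absolute value.

On the right, $\int(w_y\psi_x-w_x\psi_y)=0$ gives
\[
\int a(0)(Dw,D\psi)=a_0\int(w_y-\sigma w_x)(\psi_y+\sigma\psi_x).
\]
The functions $\psi_y+\sigma\psi_x$, $(a-a(0))D\psi$ and $\psi$ are all $O(\delta^{1/4})$ in $L^2$. By \eqref{small} and $\delta=r^{20}$, the right side of \eqref{test} is therefore bounded by
\[
C\delta^{1/4}\|Dw\|_{L^2(B_r)}+C\delta^{-2}\|Dw\|_{L^2(B_r)}^2\le C\delta^j(r^{1/2}+\delta^{j-3}).
\]
This is a contradiction for small $r$.
\end{proof}

\section{Convex Surfaces Near a Trough Point}

To use Proposition \ref{obst} we must find a point at which a given immersion has a regular height function. Let $B$ be a small disc centered at a trough point of $g_0$, so that $K_0=d^2$ near $\overline B$ and $\gamma=B\cap\{d=0\}$ is an arc with geodesic curvature $k_g>0$. Let $g_n\to g_0$ smoothly on $\overline B$. Assume that $K_n\ge0$ has finitely many zeros, all with positive definite Hessian, and that every point of $\gamma$ is a limit of zeros of $K_n$. Let $X_n\in\X(g_n)$, with normals $\nu_n$ as in Lemma \ref{osc}$(ii)$.

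\begin{proposition}\label{good}
For some $n$ there are a zero $z_n$ of $K_n$, a unit vector $\mathbf e$ with $\nu_n(z_n)\cdot\mathbf e>0$, a number $h>0$, and a linear change of normal coordinates at $z_n$, with the following property. In these coordinates the Darboux operator of $h^{-2}g_n$ satisfies \eqref{hyp} with $r=0$, and $X_n\cdot\mathbf e/h$ is regular for it.
\end{proposition}

By Lemma \ref{osc} we may assume that $X_n\to X\in\X(g_0)$ in $C^1_{loc}$ and $\nu_n\to\nu$. Locally the images of the $X_n$ are graphs over a fixed disc of $C^1$ functions whose Hessians are positive off a finite set. These functions are convex, and their Monge-Amp\`ere measures have no atoms. Hence the image of $X$ is locally the graph of a convex $C^1$ function $v$, which solves $\det D^2v=K_0(1+|Dv|^2)^2$ in the sense of Alexandrov, with $K_0$ evaluated at the corresponding point of the surface. Off $\gamma$, Theorem \ref{pos} shows that $X$ is smooth with $\II>0$. The standard facts on Alexandrov solutions used below are in \cite{Fi}.

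\begin{lemma}\label{point}
Parametrize $\gamma$ by arc length, and put $F(s,s')=\nu(\gamma(s))\cdot\big(X(\gamma(s'))-X(\gamma(s))\big)$. There are $s$ and $c>0$ such that $F(s,s')\ge c(s'-s)^2$ for all $s'$ near $s$.
\end{lemma}

\begin{proof}
Let $\mathbf t,\mathbf n$ be the images under $DX$ of the unit tangent and normal of $\gamma$. On the curves parallel to $\gamma$ we have $\mathbf t'=k_g\mathbf n+\II(\mathbf t,\mathbf t)\nu$. The nonnegative functions $\II(\mathbf t,\mathbf t)$ have locally bounded integrals, as in Lemma \ref{osc}. In the limit, $d\mathbf t=k_g\mathbf n\,ds+\nu\,d\sigma$ on $\gamma$, for a measure $\sigma\ge0$ without atoms. Thus
\begin{equation}\label{Fss}
F(s,s')=\int_s^{s'}(s'-q)\,\big[k_g(q)\,\nu(s)\cdot\mathbf n(q)\,dq+\nu(s)\cdot\nu(q)\,d\sigma(q)\big].
\end{equation}
The first term is $o((s'-s)^2)$. If $\sigma\ne0$, its distribution function has a derivative in $(0,+\infty]$ at some point $s$, and this point has the required property.

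Suppose that $\sigma=0$, and restrict to a short arc, on which $F\ge0$ by convexity. The space curve $X\circ\gamma$ is $C^2$. Let $\mathbf e_1,\mathbf e_2$ solve $\mathbf e_i'=-(\mathbf e_i\cdot\mathbf t')\mathbf t$ and agree with $\mathbf n,\nu$ at one point. Then $(\mathbf n,\nu)$ is the rotation of $(\mathbf e_1,\mathbf e_2)$ through a continuous angle $\vartheta$, and
\[
\nu(s)\cdot\mathbf n(q)=\sin(\vartheta(q)-\vartheta(s))+O((q-s)^2).
\]
If $\vartheta$ is not constant then, after reversing the parameter if necessary, $\vartheta(s_2)<\vartheta(s_1)$ for some $s_1<s_2$. For small $c>0$ the maximum of $\vartheta(q)+cq$ on $[s_1,s_2]$ is attained at some $s<s_2$. Then $\vartheta(q)-\vartheta(s)\le-c(q-s)$ on $[s,s_2]$, and \eqref{Fss} is negative for $s'$ slightly larger than $s$, which is impossible.

If $\vartheta$ is constant, then $\nu'=-(\nu\cdot\mathbf t')\mathbf t=0$, so the arc lies in a single supporting plane. The arc is not straight, so the convex surface contains an open piece of that plane. This contradicts $\II>0$ off $\gamma$.
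\end{proof}

Let $z_*$ be the point given by Lemma \ref{point}. Use normal coordinates at $z_*$, with the $x$-axis tangent to $\gamma$. After an isometry of $\R^3$ we have $X=(\pi,u)$, where $\pi(0)=0$, $D\pi(0)$ is the identity, $u=v\circ\pi\ge0$, $u(0)=0$ and $Du(0)=0$.

\begin{lemma}\label{blow}
There are a sequence $h\to0$ and invertible linear maps $L\to0$ such that $u(Lz)/h$ converges uniformly near the origin to a smooth function $U$, with $\det D^2U=cy^2$, $c>0$, and $U_{xx}(0)>0$. For the Darboux operators of $h^{-2}L^*g_0$ we have $\Gamma\to0$, $k\to cy^2$ and $f\to1$ smoothly on compact sets.
\end{lemma}

\begin{proof}
A short ray from the origin meets $\gamma$ in at most two points. Elsewhere on it $X''$ is a nonnegative multiple of $\nu$, so $|\pi''|\le o(1)u''$. Two integrations give
\begin{equation}\label{proj}
\pi(z)-z=o(u(z))\quad\text{as }z\to0 .
\end{equation}
A segment on which $v=0$ would have to lie in $\pi(\gamma)$, so by Lemma \ref{point} the sections $S_h=\{v<h\}$ shrink to the origin. Put $l_1=\sup_{S_h}|z|$ and $l_2=\sup_{S_h}|y|$. As $Dv(0)=0$, $S_h$ contains a disc about the origin whose radius divided by $h$ tends to infinity. In particular $h=o(l_2)$.

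We claim that $l_1^2=o(l_2)$. Otherwise $l_2\le Cl_1^2$ along a sequence. By \eqref{proj}, the preimage under $\pi$ of a farthest point of $\overline S_h$ then lies within $O(l_1^2)$ of a point of $\gamma$ whose distance from the origin is comparable to $l_1$. At the latter point $u\le h+o(l_1^2)=o(l_1^2)$, contrary to Lemma \ref{point}.

By John's lemma, choose $L$ so that $L^{-1}S_h$ contains a unit disc and lies in $B_4$. After composing $L$ with a rotation, the second component of $Lz$ is $ly$, with $l_2/4\le l\le l_2$. Thus
\begin{equation}\label{Lb}
\|L\|^2\le l_1^2=o(l),\qquad h\|L^{-1}\|\to0 .
\end{equation}
The cubic Taylor polynomial of $K_0$ is $c_1y^2$, $c_1>0$, plus $y$ times a quadratic form. Hence $l^{-2}K_0(Lz)\to c_1y^2$ smoothly on compact sets. By \eqref{proj} and \eqref{Lb}, $L^{-1}\pi^{-1}L$ tends uniformly to the identity on $L^{-1}S_h$. So $v_h(z)=v(Lz)/h$ satisfies
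\[
\det D^2v_h=c_h(y^2+o(1))\quad\text{in }L^{-1}S_h,\qquad c_h=c_1(l\det L/h)^2,
\]
with $v_h\ge v_h(0)=0$ and $v_h=1$ on the boundary.

The gradient of $v_h$ is bounded on a disc of radius $\frac12$, so $c_h$ is bounded above. Alexandrov's maximum principle bounds $c_h$ below, keeps the origin away from the boundary, and makes the $v_h$ equicontinuous. Along a subsequence $c_h\to c>0$ and $v_h\to U$, where $\det D^2U=cy^2$ in a convex domain $\Omega\ni0$, $U\ge U(0)=0$, and $U=1$ on $\partial\Omega$. By \eqref{proj}, $u(Lz)/h$ has the same limit near the origin.

To see that $U$ is smooth near the origin, let $U^*(p,y)=\max_x(px-U(x,y))$. For small $p$ and $y$ the maximum is attained inside $\Omega$. The solutions with right side $c(y^2+\epsilon)$ and the same boundary values are smooth in $\Omega$ and converge uniformly to $U$. Their transforms satisfy $U^*_{yy}+c(y^2+\epsilon)U^*_{pp}=0$. Hence $U^*_{yy}+cy^2U^*_{pp}=0$ near the origin, and $U^*$ is smooth by \cite{Ho}.

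The function $U^*_{pp}\ge0$ solves the same equation, so by Bony's maximum principle \cite{Bo} it is positive or identically zero. In the second case $U(\cdot,y)$ would have a corner for small $y\neq0$. This is impossible, because in two dimensions Alexandrov solutions are smooth where the right side is smooth and positive. So $U^*_{pp}>0$. Since $U^*_p(0,0)=0$, inverting the transform shows that $U$ is smooth near the origin, with $U_{xx}=1/U^*_{pp}>0$.

Finally, by the Gauss lemma $g_0=dx^2+dy^2-q(z)(x\,dy-y\,dx)^2$ with $q$ smooth. The Jacobi equation gives $q(z)=2\int_0^1s(1-s)K_0(sz)\,ds+O(|z|^6)$. So the cubic Taylor polynomial of $q$ has the same form as that of $K_0$, and $h^{-2}(\det L)^2q(Lz)$ is bounded in $C^\infty$ on compact sets. Thus $h^{-2}L^*g_0$ differs by a smoothly bounded term from the constant matrix $h^{-2}L^TL$, whose inverse tends to zero by \eqref{Lb}. It follows that $\Gamma\to0$ and $f\to1$, while $k=h^{-2}(\det L)^2(K_0\det g_0)(Lz)\to cy^2$.
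\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
Choose zeros $z_n\to z_*$, and normal coordinates for $g_n$ at $z_n$ converging smoothly to those at $z_*$. In them $g_n$ is Euclidean up to $O(|z|^4)$, since $K_n=O(|z|^2)$. Let $\mathbf e=\nu(z_*)$. For each pair $(h,L)$ of Lemma \ref{blow}, take $n$ so large that the conclusions of that lemma remain true for the metrics $h^{-2}L^*g_n$ and the functions $X_n(Lz)\cdot\mathbf e/h$. The operators then satisfy \eqref{hyp} uniformly, with $r=0$.

By Lemmas \ref{height} and \ref{osc} these functions are convex solutions. They are uniformly bounded and convex along geodesics, and $\Gamma\to0$, so they are uniformly Lipschitz on a smaller disc. Proposition \ref{reg} applies.
\end{proof}

\section{Construction of the Examples}

We first exclude immersions obeying a given bound on a given disc.

\begin{proposition}\label{patch}
Let $B$ be a sufficiently small disc centered at a trough point of $g_0$, and let $B'$ be the concentric disc of twice the radius. For all $j\ge6$, $\alpha\in(2/3,1)$, $H$ and $\epsilon>0$, there is $\varphi\in C_c^\infty(B')$ with $\|\varphi\|_{C^{j-1}}<\epsilon$ such that $\X(e^{2\varphi}g_0)$ is empty.
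\end{proposition}

\begin{proof}
Suppose not. Complete $d$ to a coordinate system $(s,d)$ near $\overline{B'}$. Solve $\Delta_{g_0}\phi_n=-\sin^2(ns)$ in $B'$, and cut $\phi_n$ off outside $B$. Choose $\epsilon_n>0$ so that $\epsilon_n\phi_n\to0$ in $C^\infty$, and set $g_n=e^{2\epsilon_n\phi_n}g_0$. On $B$,
\[
K_n=e^{-2\epsilon_n\phi_n}\big(d^2+\epsilon_n\sin^2(ns)\big),
\]
so these metrics satisfy the hypotheses of Section 5.

Fix a nonzero, nonnegative, radial $\chi_0\in C_c^\infty(\R^2\setminus\{0\})$. Near each zero of $K_n$ in $B$ define, in normal coordinates for $g_n$,
\begin{equation}\label{phi}
\varphi_{n,r}=r^2|z|^2+\delta^j\chi_0(z/\delta),\qquad\delta=r^{20},
\end{equation}
and extend by cutoffs independent of $r$. Then $\varphi_{n,r}\to0$ in $C^{j-1}$ as $r\to0$. By assumption, for each large $n$ and all small $r$ there is $X_{n,r}\in\X(e^{2\varphi_{n,r}}g_n)$. Along a sequence $r\to0$ these converge, after translations, uniformly and in $W^{1,2}$ to some $X_n\in\X(g_n)$.

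Fix $n$, $z_n$, $\mathbf e$, $h$ and the coordinates given by Proposition \ref{good}, and let $g=h^{-2}g_n$. The Darboux operator of $e^{2\varphi}g$ can be written with
\[
k=(K_g-\Delta_g\varphi)\det g,\qquad f=e^{2\varphi}-|p|_g^2 .
\]
Its Christoffel symbols differ from those of $g$ by a linear expression in $D\varphi$, and its density is $e^{2\varphi}\mu$. So the first term of \eqref{phi} gives operators $\Phi'_r$ satisfying (A), and adding the second gives operators $\Phi_r$ satisfying (B). By Lemma \ref{height}, the functions $u_r=X_{n,r}\cdot\mathbf e/h$ are uniformly Lipschitz solutions of $\Phi_r$. They converge uniformly to the regular function $u_0=X_n\cdot\mathbf e/h$.

It remains to check convexity. The perturbed curvature is positive for $Cr<|z|<s_1$, with $s_1$ fixed. By Lemma \ref{osc}$(i)$, the normal $\nu_{n,r}$ has oscillation as small as we please on $B_{s_0}\setminus\overline B_{r^{3/4}}$, if $s_0$ is small and then $r$ is small. Since $\nu_{n,r}\to\nu_n$ in $L^2$, we get $\nu_{n,r}\cdot\mathbf e>0$ on this annulus. So $\nabla^2u_r$ is definite there. It is positive for small $r$, because $\nabla^2u_0>0$ off the origin. This contradicts Proposition \ref{obst}.
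\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Choose discs $B_i$, $i\ge6$, centered at trough points and tending to the origin, whose doubles have disjoint closures not containing the origin. Let $\varphi_i$ be given by Proposition \ref{patch} on $B_i$, with $j=H=i$, $\alpha=\frac23+\frac1i$ and $\epsilon=2^{-i}$. The series $\varphi=\sum\varphi_i$ converges in $C^\infty$, and its partial sums vanish near the origin. So $\varphi$ vanishes there to infinite order. An isometric immersion of $e^{2\varphi}g_0$ near the origin, in either of the two classes, would restrict for large $i$ to an element of $\X(e^{2\varphi_i}g_0)$ on $B_i$. That set is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For any $c>0$ take
\begin{equation}\label{K0}
K_0=c\,x^{\ell-2}(y-x^2)^2\quad(\ell<\infty),\qquad K_0=e^{-1/x^2}(y-x^2)^2\quad(\ell=\infty).
\end{equation}
Let $g_0=dx^2+J^2dy^2$, where $J_{xx}=-K_0J$, $J(0,y)=1$ and $J_x(0,y)=0$. This metric has curvature $K_0$, and its Christoffel symbols vanish at the origin. Hence $(x,x^2)$ is a trough point for all small $x>0$. Theorem \ref{t3} applies, and does not change the Taylor series of the curvature at the origin.
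\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Start from \eqref{K0}, use the Euclidean metric as background, and replace each conformal change by $K\mapsto K-\Delta\varphi$. Let $\X(K)$ consist of the solutions of \eqref{pgc} on $B$ with $\|Du\|_{L^\infty}+\|D^2u\|_{L^2}\le H$. Sections 3 and 4 apply as they stand, with $\Gamma=0$ and $\mu=1$. The rest of the argument changes in three places.

First, by \cite{LMP} a $W^{2,2}$ function with $\det D^2u\ge\text{const}>0$ is $C^1$ and locally convex or concave. Mollification shows that it is, up to sign, an Alexandrov solution. So solutions are smooth where $K>0$, by two-dimensional regularity theory \cite{Fi}. This replaces Theorem \ref{pos}. The proof of Lemma \ref{osc} then applies to the bounded open map $Du$ in place of $\nu$, with discs in place of caps. The choice of normal becomes the choice between $u$ and $-u$.

Second, in Lemma \ref{point} parametrize the parabola by $x$, and let $F(s,s')$ be the height of $u(\gamma(s'))$ above the tangent plane at $\gamma(s)$. With $\vartheta=u_y\circ\gamma$, formula \eqref{Fss} becomes
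\[
F(s,s')=\int_s^{s'}(s'-q)\big[2(\vartheta(q)-\vartheta(s))\,dq+d\sigma(q)\big],
\]
and the same three cases prove the lemma.

Third, in Lemma \ref{blow} and Proposition \ref{good} we subtract the tangent affine function at $z_*$ instead of rotating the surface. Then $\pi$ is the identity. The rescaled operators have $k=h^{-2}(\det L)^2K(Lz)$ and $f=(1+|Du(z_*)+hL^{-T}p|^2)^2$. By \eqref{Lb}, $f$ tends to a positive constant, as Proposition \ref{reg} allows.

The proofs of Proposition \ref{patch} and Theorem \ref{t3} now give $\varphi$, vanishing to infinite order at the origin, such that $K=K_0-\Delta\varphi$ has the required property.
\end{proof}

\end{document}
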